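\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,textwidth=145mm,textheight=220mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\frakH}{\mathfrak{H}}
\newcommand{\frakK}{\mathfrak{K}}
\newcommand{\frakr}{\mathfrak{r}}
\newcommand{\fraks}{\mathfrak{s}}
\newcommand{\Cc}{\mathcal{C}_{c}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\supp}{supp}

\title{Haar systems and the Fell compactification of a groupoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Timmermann showed that the Fell compactification turns a locally
  compact, possibly non-Hausdorff groupoid with open range map into a
  locally compact Hausdorff groupoid. We prove that in the second
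  countable case, both groupoids carry Haar systems, one extending the
  other. For Hausdorff groupoids, this confirms a conjecture of Deitmar.
  It also extends the geometric description of the left-regular
  representation of Khoshkam and Skandalis beyond the \'etale case.
\end{abstract}

\section{Introduction}

In \cite{tim}, Timmermann used a compactification of Fell \cite{fell} to
associate a locally compact Hausdorff groupoid $\frakH G$ to every locally
compact groupoid $G$ with open range map and Hausdorff unit space. To do
analysis on $\frakH G$, one needs a Haar system, and \cite{tim} supplies
one only if $G$ is \'etale. Later work on this ``Hausdorff cover''
concerns \'etale groupoids or passes to an \'etale transversal
\cite{bghl,hume1,hume2}. We strengthen Timmermann's theorem as follows:
$\frakH G$ always has open range map, every Haar system on $G$ extends
uniquely to $\frakH G$, and \emph{if $G$ is second countable, then $G$ and
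$\frakH G$ do have Haar systems} (Theorem \ref{theorem:fell}).

The last assertion is the main point, and it is new even if $G$ is
Hausdorff, that is, if $\frakH G=G$. A groupoid with a Haar system has
open range map \cite{renault,seda2}, and Williams asked about the converse
\cite{williams}. Deitmar gave a non-metrizable counterexample and
conjectured that the converse holds for second countable groupoids
\cite{deitmar}. Existence was known for \'etale groupoids, for Lie
groupoids \cite{paterson}, for bundles of groups \cite[Lemma
1.3]{renault2}, and, in the second countable Hausdorff case, for
transitive groupoids \cite{seda1,williams} and proper principal groupoids
\cite{blanchard,williams}. It was also known to pass to equivalent
groupoids in that case \cite{williams}, and to certain extensions
\cite{deitmar}. A related selection of invariant measures on compact
metric spaces appears in \cite{ishiki}.

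We prove the conjecture in Section \ref{section:haar}, without assuming
that $G$ is Hausdorff and with second countability replaced by two weaker
conditions. Section \ref{section:fell} treats $\frakH G$. In Section
\ref{section:relations}, we describe the left-regular representation of
Khoshkam and Skandalis \cite{khoshkam} in terms of $\frakH G$ and show
that neither of our two conditions can be omitted. We first fix
terminology and state what we use from \cite{fell,tim}.

\paragraph{Groupoids and Haar systems}
As in \cite{tim}, \emph{compact} means quasi-compact and Hausdorff, and a
space is \emph{locally compact} if each point has a compact
neighbourhood. By a \emph{locally compact groupoid} we mean a topological
groupoid $G$ that is locally compact and whose unit space $G^{0}$ is
Hausdorff. Then $G^{0}$ is locally compact, and the composable pairs form
a closed subset of $G\times G$. Hence $CC'$ is quasi-compact if
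$C,C'\subseteq G$ are. Each fibre $G^{u}=r^{-1}(u)$ is closed in $G$ and
Hausdorff. Indeed, if a net $(x_{i})_{i}$ in $G^{u}$ converges to $x$ and
to $y$, then the constant net $x_{i}x_{i}^{-1}=u$ converges to $xy^{-1}$,
and points of $G$ are closed.

If $U\subseteq G$ is open and Hausdorff, we extend each $f\in C_{c}(U)$ by
$0$ and write $\supp f$ for its support in $U$. The linear span of all
these functions is denoted by $\Cc(G)$. A family
$\lambda=(\lambda^{u})_{u\in G^{0}}$ of positive Radon measures on the
fibres $G^{u}$ is \emph{invariant} if
$x\lambda^{s(x)}=\lambda^{r(x)}$ for all $x\in G$, and \emph{continuous}
if $u\mapsto\lambda^{u}(f)$ is continuous for all $f\in\Cc(G)$. It is a
\emph{Haar system} if it is invariant and continuous and
$\supp\lambda^{u}=G^{u}$ for all $u$.

\paragraph{The Fell compactification}
A net in $G$ is \emph{primitive} if it converges to each of its cluster
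points. The limit sets of primitive nets form a compact space $\frakK G$,
whose topology is generated by the sets
$\calU_{U}=\{A\mid A\cap U\neq\emptyset\}$ for open $U$ and
$\calU^{Q}=\{A\mid A\cap Q=\emptyset\}$ for quasi-compact $Q$. If
$(x_{i})_{i}$ is primitive, then $(\{x_{i}\})_{i}$ converges to its limit
set \cite{fell}. We put $\frakH G=\frakK G\setminus\{\emptyset\}$ and
regard $G$ as a dense subset of $\frakH G$ via the map $x\mapsto\{x\}$,
which need not be continuous. Each $A\in\frakH G$ is closed in $G$ and
meets each open Hausdorff set in at most one point.

\begin{theorem}[{\cite[Proposition 2.1, Theorem 2.2, Lemmas 2.4, 2.5]{tim}}]
  \label{theorem:tim}
  Let $G$ be a locally compact groupoid with open range map.
  \begin{enumerate}
  \item With multiplication and inversion of subsets, $\frakH G$ is a
    locally compact Hausdorff groupoid. Its unit space $Y$ is the closure
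    of $G^{0}$, its range and source maps are $\frakr(A)=AA^{-1}$ and
    $\fraks(A)=A^{-1}A$, and $A=x\fraks(A)=\frakr(A)x$ for all $x\in A$.
  \item The maps $r,s$ extend to continuous maps
    $\tilde r,\tilde s\colon\frakH G\to G^{0}$, and $G$ acts continuously
    on $\frakH G$ from the left and from the right by multiplication.
  \end{enumerate}
\end{theorem}

The statements about the right action follow from those about the left
action by inversion. We put $p=\tilde r|_{Y}=\tilde s|_{Y}$. Each $H\in Y$
is a subgroup of the isotropy group of $G$ at $p(H)$.

\section{Haar systems on locally compact groupoids}
\label{section:haar}

\begin{theorem}\label{theorem:haar}
  Let $G$ be a locally compact groupoid such that
  \begin{enumerate}
  \item[(a)] $G^{0}$ is paracompact, and
  \item[(b)] each unit has an open Hausdorff neighbourhood $W\subseteq G$
    such that $W\cap G^{0}$ is a $G_{\delta}$-subset of $W$.
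  \end{enumerate}
  Then $G$ has a Haar system if and only if its range map is open. In
  particular, every second countable locally compact groupoid with open
  range map has a Haar system.
\end{theorem}

As in the classical construction of Haar measure, we count points at finer
and finer scales. The resulting functionals are invariant and continuous,
but only approximately additive. A cluster point of them need not be
continuous, so we must make them converge uniformly, in the spirit of
Cartan's argument for groups \cite{cartan} and of the successive
approximations in Michael's selection theorem \cite{michael}. To achieve
this, we replace the normalizing constant by a weight function on $G^{0}$,
which is adjusted whenever the scale is refined.

The construction is local and takes four lemmas. Until the proof of the
theorem, we assume that $r$ is open, and we fix an open Hausdorff set
$W=W^{-1}\subseteq G$ and a compact set $L\subseteq W\cap G^{0}$ that is a
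$G_{\delta}$-subset of $W$. Let $O$ be the interior of $L$ in $G^{0}$. A
\emph{weight} is a non-negative function in $C_{c}(O)$.

Being a compact $G_{\delta}$-set, $L$ has a countable neighbourhood base
in $W$. By compactness of $L$, each neighbourhood of $L$ contains $VV$ for
some neighbourhood $V$ of $L$. We can therefore choose a neighbourhood
base $(V_{n})_{n\geq0}$ of $L$ consisting of compact subsets of $W$ such
that
\[
  V_{n}=V_{n}^{-1},\qquad V_{n+1}V_{n+1}\subseteq V_{n},\qquad
  V_{n+1}\subseteq\operatorname{int}V_{n}.
\]
Choose $\phi_{n}\in C_{c}(W)$ such that
$1_{V_{n+1}}\leq\phi_{n}\leq1_{V_{n}}$ and
$\phi_{n}(x^{-1})=\phi_{n}(x)$ for all $x$.

Put $Z^{u}=G^{u}\cap s^{-1}(L)$, and let $\calF^{u}$ be the set of all
bounded non-negative functions on $Z^{u}$ that vanish outside a compact
set. Functions on $G$ or $G^{u}$ are tacitly restricted to $Z^{u}$. For
$x\in Z^{u}$ and $f\in\calF^{u}$, let
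\[
  B_{n}(x)=\{y\in Z^{u}\mid x^{-1}y\in V_{n}\},\qquad
  f^{[n]}(x)=\sup_{y\in B_{n}(x)}f(y).
\]
Then $f^{[n]}\in\calF^{u}$, and $y\in B_{n}(x)$ if and only if
$x\in B_{n}(y)$. We call $S\subseteq Z^{u}$ \emph{$n$-small} if
$S^{-1}S\subseteq V_{n}$.

\begin{lemma}\label{lemma:uniform}
  Let $U\subseteq G$ be an open Hausdorff set or a fibre of $r$.
  \begin{enumerate}
  \item For each quasi-compact $C\subseteq G$ and each $n$, there is a
    number $N(C,n)$ such that every set $C\cap Z^{u}$ is a union of
    $N(C,n)$ sets that are $n$-small.
  \item Let $f\in C_{c}(U)$ and $\eta>0$. For all large $n$, we have
    $(\supp f)V_{n}\subseteq U$, and $|f(x)-f(y)|\leq\eta$ whenever
    $x^{-1}y\in V_{n}$.
  \item If $C\subseteq U$ is compact and $CV_{n}\subseteq U$, then
    $(x,y)\mapsto\phi_{n}(x^{-1}y)$ is continuous on
    $C\,{}_{r}{\times}_{r}\,C$.
  \end{enumerate}
\end{lemma}
\begin{proof}
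  1. Each point of the quasi-compact set $C\cap s^{-1}(L)$ has a
  neighbourhood $S$ such that $S^{-1}S\subseteq V_{n}$.

  2. Let $C=\supp f$. Consider the pairs $(x,z)\in C\times G$ that either
  are not composable or satisfy $xz\in U$ and $|f(xz)-f(x)|<\eta$. They
  form an open subset of $C\times G$ that contains $C\times L$, and hence
  contains $C\times V_{n}$ for large $n$. Since $V_{n}$ is symmetric, the
  estimate follows if $x$ or $y$ lies in $C$. Otherwise, it is trivial.

  3. The function is lower semicontinuous because $\phi_{n}$ is lower
  semicontinuous on $G$. Assume that $(x_{i},y_{i})\to(x,y)$ in
  $C\,{}_{r}{\times}_{r}\,C$ and $\phi_{n}(x_{i}^{-1}y_{i})\geq t>0$ for
  all $i$. Along a subnet, $x_{i}^{-1}y_{i}$ converges to some
  $z\in V_{n}$ with $\phi_{n}(z)\geq t$. This subnet of $(y_{i})_{i}$
  converges to both $y$ and $xz$ in the Hausdorff space $U$. Thus
  $x^{-1}y=z$ and $\phi_{n}(x^{-1}y)\geq t$.
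\end{proof}

Let $n\geq1$ and let $w$ be a weight. To a finite sequence
$\xi=(x_{1},\dots,x_{l})$ in $Z^{u}$, we associate the measure
\[
  \mu_{\xi}=\sum_{i=1}^{l}w(s(x_{i}))
  \prod_{j<i}\bigl(1-\phi_{n}(x_{j}^{-1}x_{i})\bigr)\,\delta_{x_{i}},
\]
and we define the \emph{packing functional}
\[
  P^{u}_{n,w}(f)=\sup_{\xi}\mu_{\xi}(f)\qquad(f\in\calF^{u}).
\]
The index $u$ is omitted when the fibre is clear. This functional is
monotone in $f$ and in $w$, positively homogeneous and subadditive, and it
ignores the values of $f$ at the zeros of $w\circ s$. Moreover,
\begin{equation}\label{eq:basic}
  \begin{gathered}
    P^{r(z)}_{n,w}(f)=P^{s(z)}_{n,w}(f(z\,\cdot\,)),\qquad
    P_{n,wh}(f)=P_{n,w}(f\cdot(h\circ s)),\\
    P_{n,w}(1_{\{x\}})=w(s(x))
  \end{gathered}
\end{equation}
for $z\in G$, $x\in Z^{u}$ and non-negative $h\in C(G^{0})$.

\begin{lemma}\label{lemma:packing}
  Let $P=P_{n,w}$.
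  \begin{enumerate}
  \item If $C\subseteq G$ is quasi-compact, then
    $\sup_{u}P^{u}(1_{C})<\infty$.
  \item If $U\subseteq G$ is open and Hausdorff, $0\leq f\in C_{c}(U)$ and
    $(\supp f)V_{n}\subseteq U$, then $u\mapsto P^{u}(f)$ is continuous.
    This applies to $f=\phi_{k}$ for all $k\geq1$.
  \item For each compact $C\subseteq Z^{u}$, there is a finitely supported
    measure $\nu$ on $Z^{u}$ such that $\nu(f)\leq P(f)$ for all
    $f\in\calF^{u}$, and $P(f)\leq\nu(f^{[n]})$ for all $f\in\calF^{u}$
    that vanish outside $C$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Deleting a term of $\xi$ does not decrease the coefficients of the other
  terms in $\mu_{\xi}$. To compute $P(f)$, we may therefore assume that
  every term contributes a positive amount to $\mu_{\xi}(f)$. If $f$
  vanishes outside a quasi-compact set $C$, the terms then lie in $C$ and
  satisfy $x_{j}^{-1}x_{i}\notin V_{n+1}$ for $j<i$, so that there are at
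  most $N=N(C,n+1)$ of them. This proves 1.

  2. Let $C=\supp f$. For the same reason, the supremum does not change if
  we allow terms in $G^{u}\setminus Z^{u}$, whose weight is zero. For
  $1\leq l\leq N$, let $C_{l}\subseteq C^{l}$ be the compact space of all
  $l$-tuples with a common range. By Lemma \ref{lemma:uniform},
  $\xi\mapsto\mu_{\xi}(f)$ is continuous on $C_{l}$. For $t>0$, the set
  $\{u\mid P^{u}(f)\geq t\}$ is thus a finite union of continuous images
  of compact spaces, and is closed.

  Next, let $P^{u}(f)>t\geq0$. Choose $\xi=(x_{1},\dots,x_{l})$ in $G^{u}$
  such that $\mu_{\xi}(f)>t$ and $f(x_{i})>0$ for all $i$. The set
  $\{f>0\}$ is open in $G$, so the $x_{i}$ have open neighbourhoods
  $U_{i}\subseteq C$ such that $\mu_{\xi'}(f)>t$ for all
  $\xi'\in C_{l}\cap\prod_{i}U_{i}$. Then $P^{u'}(f)>t$ for all $u'$ in
  $\bigcap_{i}r(U_{i})$, which is a neighbourhood of $u$ because $r$ is
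  open. The last assertion holds because $V_{k}V_{n}\subseteq W$.

  3. By Lemma \ref{lemma:uniform}, applied to $U=G^{u}$, the function
  $\xi\mapsto\mu_{\xi}(C)$ is continuous on $C^{l}$ for each $l\leq N$.
  Hence some sequence $\xi$ in $C$ satisfies $\mu_{\xi}(C)=P(1_{C})$. Put
  $\nu=\mu_{\xi}$. Clearly $\nu\leq P$.

  Let $S\subseteq C$, let $S^{+}=\bigcup_{x\in S}B_{n}(x)$, and let $\xi'$
  be any finite sequence in $Z^{u}$. Form a sequence $\xi''$ from the
  terms of $\xi$ outside $S^{+}$, followed by the terms of $\xi'$ inside
  $S$. Since $\phi_{n}(x^{-1}y)=0$ for $x\in Z^{u}\setminus S^{+}$ and
  $y\in S$,
  \[
    \nu(C\setminus S^{+})+\mu_{\xi'}(S)\leq\mu_{\xi''}(C)\leq\nu(C).
  \]
  Therefore $\mu_{\xi'}(S)\leq\nu(S^{+})$. For $S=\{f>t\}$, we have
  $S^{+}=\{f^{[n]}>t\}$, and integration over $t>0$ gives
  $\mu_{\xi'}(f)\leq\nu(f^{[n]})$.
\end{proof}

The next lemma normalizes a packing functional of scale $m$ so that it is
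bounded above and below at scale $k$. It is essential that the bounds do
not depend on $m$.

\begin{lemma}\label{lemma:normalize}
  Let $k,m\geq1$ and let $K\subseteq O$ be compact. There is a weight $v$,
  strictly positive on $K$, such that $P^{u}_{m,v}(\phi_{k})\geq1$ for all
  $u\in K$, and $P^{u}_{m,v}(1_{S})\leq4$ for all $u\in G^{0}$ and all
  $(k+1)$-small sets $S\subseteq Z^{u}$.
\end{lemma}
\begin{proof}
  If $S$ is $(k+1)$-small and $x\in S$, then
  $1_{S}\leq\phi_{k}(x^{-1}\,\cdot\,)$. By \eqref{eq:basic}, every weight
  $v$ satisfies
  \begin{equation}\label{eq:small}
    P_{m,v}(1_{S})\leq P^{s(x)}_{m,v}(\phi_{k}).
  \end{equation}
  Choose a weight $v_{0}$ that is strictly positive on $K$, and scale it
  so that $P^{u}_{m,v_{0}}(\phi_{k})\leq2$ for all $u$. Let
  $\theta\colon[0,\infty)\to[1,2]$ be continuous, equal to $2$ on $[0,1]$
  and equal to $1$ on $[2,\infty)$. By Lemma \ref{lemma:packing}, the
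  formula
  \[
    v_{j+1}(u)=v_{j}(u)\,\theta\bigl(P^{u}_{m,v_{j}}(\phi_{k})\bigr)
  \]
  defines an increasing sequence of weights.

  We claim that $P_{m,v_{j}}(1_{S})\leq4$ for all $j$ and all
  $(k+1)$-small $S$. For $j=0$, this follows from \eqref{eq:small}. If
  $v_{j+1}=v_{j}$ on $s(S)$, the value does not change in step $j$.
  Otherwise, $P^{s(x)}_{m,v_{j}}(\phi_{k})<2$ for some $x\in S$, and
  \eqref{eq:small} gives
  $P_{m,v_{j+1}}(1_{S})\leq2P_{m,v_{j}}(1_{S})<4$.

  Choose $l$ such that $2^{l}v_{0}\geq1$ on $K$, put $v=v_{l}$, and let
  $u\in K$. If $P^{u}_{m,v_{j}}(\phi_{k})\geq1$ for some $j<l$, then the
  same holds for $v$ by monotonicity. Otherwise, $v(u)=2^{l}v_{0}(u)$, and
  $P^{u}_{m,v}(\phi_{k})\geq P^{u}_{m,v}(1_{\{u\}})=v(u)\geq1$.
\end{proof}

We can now pass from one fine scale to any other while changing very
little at a given coarse scale.

\begin{lemma}\label{lemma:refine}
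  Let $k\geq1$ and $\varepsilon>0$. There is a number $n(k,\varepsilon)>k$
  with the following property. For all $n,m\geq n(k,\varepsilon)$ and
  every weight $w$, there is a weight $w'$, strictly positive wherever $w$
  is, such that $I=P_{n,w}$ and $I'=P_{m,w'}$ satisfy
  \[
    I'(f)\leq(1+\varepsilon)I(f^{[k-1]})\quad\text{and}\quad
    I(f)\leq(1+\varepsilon)I'(f^{[k-1]})
  \]
  for all $u\in G^{0}$ and $f\in\calF^{u}$.
\end{lemma}
\begin{proof}
  Let $M=4N(V_{k-1},k+1)$. Choose $\eta>0$ such that
  $(1+\eta M)^{2}\leq1+\varepsilon$ and
  $(1-\eta M)(1+\varepsilon)\geq1$. By Lemma \ref{lemma:uniform}, there is
  $n_{0}>k$ such that $|\phi_{k}(x)-\phi_{k}(y)|\leq\eta$ whenever
  $x^{-1}y\in V_{n_{0}}$. We put $n(k,\varepsilon)=n_{0}$.

  Given $n,m\geq n_{0}$ and $w$, let $v$ be the weight that Lemma
  \ref{lemma:normalize} provides for $K=\supp w$, and define
  \[
    J=P_{m,v},\qquad q(u)=\frac{1}{\max\{1,J^{u}(\phi_{k})\}},\qquad
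    h(u)=P^{u}_{n,wq}(\phi_{k}),\qquad w'=vh.
  \]
  The functions $q$ and $h$ are continuous by Lemma \ref{lemma:packing},
  and $h\geq wq$. Thus $w'$ is a weight that is strictly positive wherever
  $w$ is, and $I'(f)=J(f\cdot(h\circ s))$.

  Fix $u\in G^{0}$. For $x,y\in Z^{u}$, put
  \[
    \psi(x,y)=\phi_{k}(x^{-1}y),\qquad
    \kappa(x,y)=q(s(x))\psi(x,y),\qquad
    \beta(x,y)=1_{V_{k-1}}(x^{-1}y).
  \]
  The kernels $\psi$ and $\beta$ are symmetric. By \eqref{eq:basic} and
  the choice of $v$ and $M$,
  \begin{equation}\label{eq:kernel}
    I(\kappa(\cdot,y))=h(s(y)),\qquad J(\beta(x,\cdot))\leq M,\qquad
    J(\kappa(x,\cdot))\leq1,
  \end{equation}
  with equality in the last relation if $w(s(x))>0$. The choice of $n_{0}$
  and the inclusion $V_{n_{0}}V_{k}\subseteq V_{k-1}$ give
  \begin{equation}\label{eq:slow}
    |\psi(x',y)-\psi(x,y)|\leq\eta\beta(x,y)\qquad
    \text{for all }x'\in B_{n_{0}}(x).
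  \end{equation}
  Let $f\in\calF^{u}$, and choose a compact set $C\subseteq Z^{u}$ that
  contains $B_{k}(x)$ whenever $f(x)>0$.

  \emph{The first inequality.} Let $x'\in B_{n}(x)$. Applying $J$ in the
  variable $y$ to \eqref{eq:slow}, we get
  $J^{s(x)}(\phi_{k})\leq J^{s(x')}(\phi_{k})+\eta M$, and hence
  $q(s(x'))\leq(1+\eta M)q(s(x))$. Since $q\leq1$, it follows that
  \[
    \kappa(x',y)\leq\kappa^{+}(x,y):=
    (1+\eta M)\bigl(\kappa(x,y)+\eta\beta(x,y)\bigr).
  \]
  The function $\kappa^{+}(x,\cdot)$ vanishes outside $B_{k-1}(x)$, and
  $J(\kappa^{+}(x,\cdot))\leq1+\varepsilon$ by \eqref{eq:kernel}. Let
  $\nu$ be the measure that Lemma \ref{lemma:packing} provides for $I$ and
  $C$. If $f(y)>0$, then
  \[
    h(s(y))=I(\kappa(\cdot,y))\leq\nu\bigl(\kappa(\cdot,y)^{[n]}\bigr)
    \leq\sum_{x}\nu(\{x\})\kappa^{+}(x,y).
  \]
  The sum is finite, and sublinearity of $J$ yields
  \[
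    I'(f)\leq\sum_{x}\nu(\{x\})\,J\bigl(f\cdot\kappa^{+}(x,\cdot)\bigr)
    \leq(1+\varepsilon)\,\nu(f^{[k-1]})\leq(1+\varepsilon)I(f^{[k-1]}).
  \]

  \emph{The second inequality.} Let $\mu$ be the measure that Lemma
  \ref{lemma:packing} provides for $J$ and $C$. By \eqref{eq:slow} and
  symmetry, $\kappa(x,\cdot)^{[m]}\leq\kappa(x,\cdot)+\eta\beta(x,\cdot)$.
  If $f(x)>0$ and $w(s(x))>0$, we therefore have
  \[
    1=J(\kappa(x,\cdot))\leq\mu\bigl(\kappa(x,\cdot)^{[m]}\bigr)
    \leq\mu(\kappa(x,\cdot))+\eta M.
  \]
  As $\kappa(x,y)=0$ unless $x\in B_{k}(y)$, we obtain
  \[
    (1-\eta M)f(x)\leq\sum_{y}\mu(\{y\})f^{[k]}(y)\kappa(x,y)
    \qquad\text{whenever }w(s(x))>0.
  \]
  Now sublinearity of $I$ and \eqref{eq:kernel} yield
  \[
    (1-\eta M)I(f)\leq\mu\bigl(f^{[k]}\cdot(h\circ s)\bigr)
    \leq J\bigl(f^{[k]}\cdot(h\circ s)\bigr)\leq I'(f^{[k-1]}).\qedhere
  \]
\end{proof}

\begin{proposition}\label{proposition:local}
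  For each compact $K\subseteq O$, there is an invariant continuous family
  $\lambda$ such that
  $G^{u}\cap s^{-1}(K)\subseteq\supp\lambda^{u}\subseteq s^{-1}(L)$ for
  all $u\in G^{0}$.
\end{proposition}
\begin{proof}
  Choose an increasing sequence $(n_{k})_{k\geq2}$ with
  $n_{k}\geq n(k,2^{-k})$, and a weight $w_{2}$ that is strictly positive
  on $K$. Given $w_{k}$, let $w_{k+1}$ be the weight that Lemma
  \ref{lemma:refine} provides for $k$, $\varepsilon=2^{-k}$, $n=n_{k}$,
  $m=n_{k+1}$ and $w=w_{k}$. Put $I_{k}=P_{n_{k},w_{k}}$ and
  $a_{k}=\prod_{j\geq k}(1+2^{-j})$. Every product
  $V_{k-1}V_{k}\cdots V_{j}$, and also its inverse, is contained in
  $V_{k-2}$. Iterating the two inequalities of the lemma, we get
  \begin{equation}\label{eq:cauchy}
    I_{l}(f)\leq a_{k}I_{k}(f^{[k-2]}),\qquad
    I_{k}(f)\leq a_{k}I_{l}(f^{[k-2]})
    \qquad(l\geq k\geq2,\ f\in\calF^{u}).
  \end{equation}

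  Let $U$ be an open Hausdorff set or a fibre of $r$, let
  $0\leq f\in C_{c}(U)$, and put $C=(\supp f)V_{0}$. By \eqref{eq:cauchy}
  and Lemma \ref{lemma:packing},
  \[
    c:=\sup_{l,u}I^{u}_{l}(1_{C})\leq a_{2}\sup_{u}I_{2}^{u}(1_{CV_{0}})
    <\infty.
  \]
  By Lemma \ref{lemma:uniform}, there are numbers $\omega_{n}\to0$ such
  that $f^{[n]}\leq f+\omega_{n}1_{C}$ on every $Z^{u}$. Thus
  \eqref{eq:cauchy} implies
  \[
    |I^{u}_{l}(f)-I^{u}_{k}(f)|\leq
    (a_{k}-1)\,c\,\|f\|_{\infty}+a_{k}\,c\,\omega_{k-2}\qquad(l\geq k).
  \]
  Consequently, $\lambda^{u}(f):=\lim_{k}I^{u}_{k}(f)$ exists, uniformly
  in $u$. If $U$ is open, then $u\mapsto I^{u}_{k}(f)$ is continuous for
  large $k$ by Lemmas \ref{lemma:uniform} and \ref{lemma:packing}, and
  hence so is $u\mapsto\lambda^{u}(f)$.

  Let $f,g\in C_{c}(G^{u})$ be non-negative, and let $\nu_{k}$ be the
  measure that Lemma \ref{lemma:packing} provides for $I_{k}^{u}$ and the
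  compact set $Z^{u}\cap\supp(f+g)$. Then
  \[
    \nu_{k}(f)\leq I^{u}_{k}(f)\leq\nu_{k}(f^{[n_{k}]})
    \leq\nu_{k}(f)+c\,\omega_{n_{k}},
  \]
  so $\nu_{k}(f)\to\lambda^{u}(f)$. The same holds for $g$ and for $f+g$.
  Therefore $\lambda^{u}$ is additive and defines a Radon measure on
  $G^{u}$, which is supported in $Z^{u}$. The family $\lambda$ is
  invariant by \eqref{eq:basic}, and we have seen that it is continuous.

  Finally, let $x\in G^{u}\cap s^{-1}(K)$, and let
  $0\leq f\in C_{c}(G^{u})$ with $f(x)>1$. By Lemma \ref{lemma:uniform},
  there is $k\geq 2$ such that $f\geq1$ on $B_{k-2}(x)$. For all
  $l\geq k$, \eqref{eq:basic} and \eqref{eq:cauchy} give
  \[
    0<w_{k}(s(x))=I_{k}(1_{\{x\}})\leq a_{k}I_{l}(1_{B_{k-2}(x)})
    \leq a_{k}I_{l}(f).
  \]
  Hence $\lambda^{u}(f)>0$, and $x\in\supp\lambda^{u}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:haar}]
  If $\lambda$ is a Haar system, then for each open Hausdorff set $U$ and
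  each non-negative $f\in C_{c}(U)$, the set
  $r(\{f>0\})=\{u\mid\lambda^{u}(f)>0\}$ is open. Hence $r$ is open.

  Conversely, assume that $r$ is open. Replacing $W$ by $W\cap W^{-1}$, we
  may take the sets in (b) to be symmetric. By (a), there are a locally
  finite open cover $(O_{i})_{i}$ of $G^{0}$, each member of which lies in
  such a set $W_{i}$, and compact sets $K_{i}\subseteq O_{i}$ that cover
  $G^{0}$. Choose $\chi_{i}\in C_{c}(O_{i})$ equal to $1$ near $K_{i}$.
  Then $L_{i}=\chi_{i}^{-1}(1)$ is a compact $G_{\delta}$-subset of
  $W_{i}\cap G^{0}$, and hence of $W_{i}$. Let $\lambda_{i}$ be the family
  that Proposition \ref{proposition:local} provides for $W_{i}$, $L_{i}$
  and $K_{i}$. If $C\subseteq G$ is quasi-compact, then $s(C)$ meets only
  finitely many $L_{i}$. Therefore $\sum_{i}\lambda_{i}$ is an invariant
  continuous family of Radon measures. These have full support because the
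  $K_{i}$ cover $G^{0}$.

  If $G$ is second countable, then $G^{0}$ and every open Hausdorff set
  $W\subseteq G$ are metrizable. The set $W\cap G^{0}$ is closed in the
  open set $W\cap r^{-1}(W)$, so (a) and (b) hold.
\end{proof}

\section{Application to the Fell compactification}
\label{section:fell}

Let $G$ be a locally compact groupoid with open range map. For
$f\in\Cc(G)$ and $A\in\frakH G$, put $\tilde f(A)=\sum_{x\in A}f(x)$. This
sum has only finitely many non-zero terms.

\begin{theorem}\label{theorem:fell}
  \begin{enumerate}
  \item The locally compact Hausdorff groupoid $\frakH G$ has open range
    and source maps.
  \item For every Haar system $\lambda$ on $G$, there is a unique Haar
    system $\tilde\lambda$ on $\frakH G$ such that
    $\tilde\lambda^{\{u\}}=\lambda^{u}$ for all $u\in G^{0}$. It satisfies
    $\tilde\lambda^{H}(\tilde f)=\lambda^{p(H)}(f)$ for all $H\in Y$ and
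    $f\in\Cc(G)$.
  \item If $G$ is second countable or, more generally, satisfies (a) and
    (b) of Theorem \ref{theorem:haar}, then $G$ and $\frakH G$ have Haar
    systems.
  \end{enumerate}
\end{theorem}

The proof rests on charts for $\frakH G$. They are a local form of the
description of $\frakH G$ as a quotient of a transformation groupoid in
\cite[Proposition 2.7]{tim}; see also \cite[Section 3]{tu} for a related
space of subsets.

\begin{lemma}\label{lemma:chart}
  \begin{enumerate}
  \item For each open Hausdorff set $U\subseteq G$, the map
    $(H,x)\mapsto Hx$ is a homeomorphism from
    $Y\,{}_{p}{\times}_{r}\,U$ onto $\calU_{U}$, and $\frakr(Hx)=H$.
  \item We have $\tilde f\in C_{c}(\frakH G)$ for all $f\in\Cc(G)$. Every
    function in $C_{c}(\frakH G)$ is a uniform limit of finite sums of
    functions $(a\circ\frakr)\tilde f$, where $a\in C_{c}(Y)$ and
    $f\in\Cc(G)$, with supports in a fixed compact set.
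  \end{enumerate}
\end{lemma}
\begin{proof}
  1. The map is continuous by Theorem \ref{theorem:tim}, we have
  $x\in Hx$, and $\frakr(Hx)=HH^{-1}=H$. For $A\in\calU_{U}$, let $e(A)$
  be the unique point of $A\cap U$. The map $e$ is continuous because
  $e^{-1}(U')=\calU_{U'}$ for open $U'\subseteq U$. Since
  $A=\frakr(A)e(A)$, the map $A\mapsto(\frakr(A),e(A))$ is a continuous
  inverse.

  2. If $f\in C_{c}(U)$, then $\tilde f=f\circ e$ on $\calU_{U}$, and
  $\tilde f$ vanishes outside the compact subset
  $\frakK G\setminus\calU^{\supp f}$ of $\calU_{U}$. Hence
  $\tilde f\in C_{c}(\frakH G)$. For the second assertion, a partition of
  unity reduces us to a function $F\in C_{c}(\calU_{U})$. Regard $F$ as a
  function on the closed subset $Y\,{}_{p}{\times}_{r}\,U$ of $Y\times U$
  and extend it to an element of $C_{c}(Y\times U)$. This extension is a
  uniform limit of finite sums of functions $a\otimes f$ with supports in
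  a fixed compact set, and $a\otimes f$ corresponds to
  $(a\circ\frakr)\tilde f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:fell}]
  1. The sets $\calU_{U}$ cover $\frakH G$. In each chart, $\frakr$ is the
  projection $Y\,{}_{p}{\times}_{r}\,U\to Y$, which is open because $r$ is
  open. By inversion, $\fraks$ is open as well.

  2. Let $H\in Y$ and $u=p(H)$. By Lemma \ref{lemma:chart}, the map
  \[
    \pi_{H}\colon G^{u}\to(\frakH G)^{H},\qquad x\mapsto Hx,
  \]
  is a surjective local homeomorphism. If $\pi_{H}(x)=\pi_{H}(x')$, then
  $x'=zx$ for some $z\in H$, and left multiplication by $z$ preserves both
  $\pi_{H}$ and $\lambda^{u}$. The local images of $\lambda^{u}$ under
  $\pi_{H}$ are therefore compatible. They define the unique Radon measure
  $\tilde\lambda^{H}$ on $(\frakH G)^{H}$ whose pull-back along $\pi_{H}$
  is $\lambda^{u}$. This measure has full support, and
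  $\tilde\lambda^{\{u\}}=\lambda^{u}$.

  Let $A\in\frakH G$, $x\in A$, $H=\frakr(A)$ and $H'=\fraks(A)$. Then
  $A\,\pi_{H'}(y)=Ay=\pi_{H}(xy)$ for all $y\in G^{s(x)}$, so the
  invariance of $\lambda$ implies that of $\tilde\lambda$. If
  $f\in C_{c}(U)$ and $a\in C_{c}(Y)$, then computing in the chart
  $\calU_{U}$ we find
  \[
    \tilde\lambda^{H}(\tilde f)=\lambda^{p(H)}(f),\qquad
    \tilde\lambda^{H}\bigl((a\circ\frakr)\tilde f\bigr)
    =a(H)\lambda^{p(H)}(f).
  \]
  These expressions are continuous in $H$, and the first one is bounded.
  Each compact subset of $\frakH G$ has its indicator function dominated
  by some $\tilde f$, so its measures are bounded uniformly in $H$. Lemma
  \ref{lemma:chart} now shows that $H\mapsto\tilde\lambda^{H}(F)$ is
  continuous for all $F\in C_{c}(\frakH G)$. Uniqueness holds because
  $G^{0}$ is dense in $Y$.

  3. Combine 2.\ with Theorem \ref{theorem:haar}.
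\end{proof}

\section{Relations to other constructions}
\label{section:relations}

\paragraph{The left-regular representation}
Let $G$ be a locally compact groupoid with a Haar system $\lambda$. We
recall the construction of \cite{khoshkam} in the form used in
\cite[Section 3]{tim}. The space $\Cc(G)$ is a $*$-algebra with
\[
  (f\ast g)(x)=\int f(z)g(z^{-1}x)\,d\lambda^{r(x)}(z),\qquad
  f^{*}(x)=\overline{f(x^{-1})}.
\]
Let $D$ be the $C^{*}$-algebra of bounded functions on $G^{0}$ generated
by all $f|_{G^{0}}$ with $f\in\Cc(G)$. The Hilbert $D$-module $L^{2}(G)$
is the separated completion of $\Cc(G)\odot D$ for the inner product
$\langle f\odot a|g\odot b\rangle=a^{*}(f^{*}\ast g)|_{G^{0}}\,b$. It
carries the representation $L_{G}(f)(g\odot a)=(f\ast g)\odot a$, and
$C^{*}_{r}(G)$ is the closure of $L_{G}(\Cc(G))$.

Using $\tilde\lambda$, we can also complete $C_{c}(\frakH G)$ to a Hilbert
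$C_{0}(Y)$-module $L^{2}(\frakH G)$, with inner product
$\langle F|F'\rangle=(F^{*}\ast F')|_{Y}$. Convolution gives the
representation $L_{\frakH G}$ that defines $C^{*}_{r}(\frakH G)$. Write
$\frakr^{*}(a)$ for multiplication by $a\circ\frakr$. For \'etale $G$, the
following result is due to Timmermann \cite[Section 3]{tim}; see also
\cite{bghl}. By Theorem \ref{theorem:fell}, it now applies to every second
countable locally compact groupoid with open range map.

\begin{proposition}\label{proposition:regular}
  \begin{enumerate}
  \item Restriction to $G^{0}$ is an isomorphism $C_{0}(Y)\to D$, and
    $f\mapsto\tilde f$ is an injective $*$-homomorphism
    $\Cc(G)\to C_{c}(\frakH G)$.
  \item The formula $\Phi(f\odot a)=\tilde f\cdot(a\circ\fraks)$ defines a
    unitary $\Phi\colon L^{2}(G)\to L^{2}(\frakH G)$, and
    $\Phi L_{G}(f)\Phi^{*}=L_{\frakH G}(\tilde f)$ for all $f\in\Cc(G)$.
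  \item The resulting embedding
    $C^{*}_{r}(G)\subseteq C^{*}_{r}(\frakH G)$ has the property that
    $\frakr^{*}(C_{0}(Y))\,C^{*}_{r}(G)$ spans a dense subspace of
    $C^{*}_{r}(\frakH G)$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  1. Let $H,H'\in Y$ and $x\in H\setminus H'$. Choose an open Hausdorff
  neighbourhood $U$ of $x$ that misses $H'$, and $f\in C_{c}(U)$ with
  $f(x)=1$. Then $\tilde f(H)=1$ and $\tilde f(H')=0$. The functions
  $\tilde f|_{Y}$ thus separate points. They have no common zero and form
  a self-adjoint set, so they generate $C_{0}(Y)$. Since $G^{0}$ is dense
  in $Y$, the first assertion follows. Next, the continuous functions
  $\tilde f\ast\tilde g$ and $(f\ast g)^{\sim}$ agree on the dense set $G$
  because $\tilde\lambda^{\{u\}}=\lambda^{u}$, and hence they are equal.
  Injectivity and compatibility with the involution are clear.

  2. By 1., $\Phi$ preserves inner products and intertwines $L_{G}(f)$
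  with $L_{\frakH G}(\tilde f)$. Uniform convergence with supports in a
  fixed compact set implies convergence in $L^{2}(\frakH G)$. Therefore
  Lemma \ref{lemma:chart}, combined with inversion, shows that $\Phi$ has
  dense image.

  3. We have $\frakr^{*}(a)L_{\frakH G}(\tilde f)
  =L_{\frakH G}((a\circ\frakr)\tilde f)$, and the convergence in Lemma
  \ref{lemma:chart} implies convergence in $C^{*}_{r}(\frakH G)$.
\end{proof}

\paragraph{The counterexample of Deitmar}
The example in \cite{deitmar} is the pair groupoid of a compact space that
carries no Radon measure of full support. It shows that (b) cannot be
omitted from Theorems \ref{theorem:haar} and \ref{theorem:fell}. We show
that (a) cannot be omitted either, that (b) cannot be replaced by
metrizability of $G^{0}$, and that a Haar system on $\frakH G$ does not in
general imply the existence of one on $G$.

\begin{proposition}\label{proposition:examples}
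  There are locally compact groupoids with open range map and without a
  Haar system, of each of the following kinds:
  \begin{enumerate}
  \item Hausdorff and locally metrizable, so that (b) holds;
  \item compact, with unit space a convergent sequence;
  \item such that $\frakH G$ has a Haar system.
  \end{enumerate}
\end{proposition}
\begin{proof}
  1. Take the pair groupoid of the ordinal space $[0,\omega_{1})$. A Haar
  system would give a Radon measure of full support on this space. There
  are uncountably many isolated points, so for some $\delta>0$ a countably
  infinite set of them has all masses at least $\delta$. This set lies in
  a compact interval, which is impossible.

  We prove 2.\ and 3.\ together. Let $T=\{0,1\}^{\mathbb{N}}$, let
  $\Gamma$ be the compact group $(\Z/3)^{T}$, and let $F_{n}$ be the
  finite set of all maps $\{0,1\}^{n}\to\Z/4$. There are continuum many
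  sequences $(m_{n})_{n}$ in which each $m_{n}$ is a probability measure
  on $F_{n}$. Enumerate them as $(m^{t}_{n})_{n}$, where $t\in T$. Write
  $t|n$ for the initial segment of $t$ of length $n$, and choose
  $c_{t,n}\in\Z/4$ such that
  $m_{n}^{t}(\{a\mid a(t|n)=c_{t,n}\})\leq1/4$. Let
  $\rho\colon\Z/4\to\Z/3$ send $0,1,2,3$ to $0,1,2,2$, and define
  \[
    \tau\colon\textstyle\bigsqcup_{n}F_{n}\to\Gamma,\qquad
    \tau(a)(t)=\rho\bigl(a(t|n)-c_{t,n}\bigr)\quad\text{for }a\in F_{n}.
  \]
  This map has two properties.
  \begin{enumerate}
  \item[(i)] Given finitely many $t\in T$, their segments $t|n$ are
    distinct for large $n$. The corresponding coordinates of $\tau$ are
    then independent for the uniform probability measure on $F_{n}$, and
    each has distribution $(\frac14,\frac14,\frac12)$. In particular, the
    images of these measures converge weakly to a measure $m_{\infty}$ of
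    full support on $\Gamma$.
  \item[(ii)] For every $t$ and $n$, we have
    $m_{n}^{t}(\{a\mid\tau(a)(t)=0\})\leq\frac14$.
  \end{enumerate}

  Let $X=\bigsqcup_{n}F_{n}\cup\{\infty\}$ be the one-point
  compactification. For $\sigma=\pm1$, let $G_{\sigma}$ be the compact
  subspace of $X\times X\times\Gamma$ that consists of all points
  $(\infty,\infty,\gamma)$ and all points
  $(a,b,\tau(a)-\sigma\tau(b))$, where $a,b$ lie in the same $F_{n}$. We
  identify the latter points, which are isolated, with the pairs $(a,b)$,
  and obtain $G$ by gluing $G_{1}$ and $G_{-1}$ along the set of pairs.
  The continuous maps
  \begin{align*}
    G_{\sigma}\,{}_{s}{\times}_{r}\,G_{\sigma'}&\to G_{\sigma\sigma'}, &
    ((a,b,\gamma),(b,c,\gamma'))&\mapsto(a,c,\gamma+\sigma\gamma'),\\
    G_{\sigma}&\to G_{\sigma}, &
    (a,b,\gamma)&\mapsto(b,a,-\sigma\gamma)
  \end{align*}
  make $G$ a locally compact groupoid with unit space $X$. Algebraically,
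  it is the disjoint union of the pair groupoids $F_{n}\times F_{n}$ and
  the group $\Gamma\rtimes\{\pm1\}$. By (i), $\tau(F_{n})$ projects onto
  any given finite set of coordinates of $\Gamma$ once $n$ is large, so
  $r$ is open. The set $G_{1}$ is a compact open subgroupoid.

  Assume that $G_{1}$ has a Haar system $\lambda$. Dividing by the total
  mass, we may assume that it consists of probability measures. Then
  $\lambda^{\infty}$ is the Haar measure of $\Gamma$, and there is
  $t\in T$ such that $\lambda^{a}=\delta_{a}\times m^{t}_{n}$ for all $n$
  and $a\in F_{n}$. Choose $a_{n}\in F_{n}$. By continuity of $\lambda$,
  the distribution of $b\mapsto\tau(a_{n})(t)-\tau(b)(t)$ under
  $m^{t}_{n}$ tends to the uniform distribution on $\Z/3$. This
  contradicts (ii) and proves 2. A Haar system on $G$ would restrict to
  one on $G_{1}$, so $G$ has none either.

  It remains to determine $\frakH G$. Let $X'\subseteq X\times\Gamma$ be
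  the compact space consisting of the graph of $\tau$ and of
  $\{\infty\}\times\Gamma$, and identify these two parts with
  $\bigsqcup_{n}F_{n}$ and $\Gamma$. Let $R\subseteq X'\times X'$ be the
  closed equivalence relation whose classes are the $F_{n}$ and $\Gamma$.
  The pairs $(a,b)$ are dense in $R$ by (i). A net of such pairs that
  converges in $R$ to $(\alpha,\alpha')\in\Gamma\times\Gamma$ is primitive
  in $G$, and its limit set is
  \[
    \{(\alpha-\alpha',1),\,(\alpha+\alpha',-1)\}
    \subseteq\Gamma\rtimes\{\pm1\}.
  \]
  This set determines $(\alpha,\alpha')$ because $2$ is invertible in
  $\Z/3$. By \cite[Lemma 1.1]{tim}, a map into a locally compact Hausdorff
  space is continuous if it preserves limits of nets from a dense subset.
  We therefore obtain a continuous injection $R\to\frakH G$, which is
  multiplicative by density. The singletons in $\Gamma\rtimes\{\pm1\}$
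  form a compact subset of $\frakH G$ that is disjoint from the image of
  $R$. The union of these two sets is closed and contains $G$. Thus
  $\frakH G$ is the topological disjoint union of the groupoid $R$ and the
  compact group $\Gamma\rtimes\{\pm1\}$. By (i), the uniform probability
  measures on the classes $F_{n}$ and the measure $m_{\infty}$ on the
  class $\Gamma$ define a Haar system on $R$. This proves 3.
\end{proof}

\end{document}
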